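\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\aut}{aut}
\DeclareMathOperator{\cl}{cl}

\title{Sharp thresholds for tilings in randomly perturbed\\ sparse graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Balogh, Treglown and Wagner found how many random edges must be added to a graph of linear minimum degree to create a perfect $H$-tiling, and asked what happens when the minimum degree $\delta$ is sublinear. We answer this for every vertex-balanced graph $H$; for all other $H$ the order of the threshold follows from a theorem of Gerke and McDowell. We determine the order of the threshold for all $\delta=o(n)$, and the \emph{sharp} threshold for all such $\delta$ outside one polylogarithmic window. Unless $H$ is a forest, the leading constant jumps across this window. Above the window, the number of random edges needed is governed by the ratio of the maximum degree to the minimum degree, so the theorem of Balogh, Treglown and Wagner extends to sparse regular graphs. We also show that a largest $H$-tiling of $G_{n,p}$ misses essentially only the vertices lying in no copy of $H$, answering a question of Hahn-Klimroth, Maesaka, Mogge, Mohr and Parczyk.
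\end{abstract}
\begin{center}MSC2020: 05C35, 05C70, 05C80.\end{center}

\section{Introduction}
The appearance of a spanning subgraph in a random graph is often delayed by a few atypical vertices. For example, if $C$ is a large constant then asymptotically almost surely (a.a.s.) $G_{n,C/n}$ has a cycle through nearly all of its vertices, yet isolated vertices survive until $p$ is about $\log n/n$. Bohman, Frieze and Martin~\cite{bfm} discovered that any graph $G$ of linear minimum degree repairs these defects: $G\cup G_{n,C/n}$ is a.a.s.~Hamiltonian. The same saving of a logarithm has since been found for many spanning structures in such \emph{randomly perturbed} graphs (see e.g.~\cite{btw,bmpp,chkmm}).

Much less is known when $G$ is sparse. For Hamilton cycles, the order of the threshold was found by Hahn-Klimroth, Maesaka, Mogge, Mohr and Parczyk~\cite{hmmmp}, and the sharp threshold by Ma and Yan~\cite{my}. In this paper we treat perfect tilings.

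\subsection{Perfect tilings in random graphs}
An \emph{$H$-tiling} in a graph is a set of vertex-disjoint copies of $H$, and it is \emph{perfect} if no vertex is left uncovered. Whenever we discuss perfect $H$-tilings of an $n$-vertex graph we assume that $|H|$ divides $n$. For a graph $H$ with at least one edge, set
$$d(H):=\frac{e(H)}{|H|-1}\quad\text{and}\quad d^*(H):=\max\{d(J): J\subseteq H,\ |J|\ge2\}.$$
An \emph{atom at} $x\in V(H)$ is a minimal subgraph $J\subseteq H$ with $x\in V(J)$, $|J|\geq 2$ and $d(J)=d^*(H)$. The graph $H$ is \emph{vertex-balanced} if there is an atom at every vertex, and \emph{strictly balanced} if $H$ itself is the only atom. For vertex-balanced $H$, let $s=s(H)$ be the least integer such that every vertex has an atom with at most $s$ edges.

Ruci\'nski~\cite{ruc} showed that almost perfect $H$-tilings appear in $G_{n,p}$ at $p=n^{-1/d^*(H)}$. Gerke and McDowell~\cite{gm} proved that this is also the threshold for a perfect $H$-tiling if $H$ is not vertex-balanced. For vertex-balanced $H$, Johansson, Kahn and Vu~\cite{jkv} conjectured that the threshold is $n^{-1/d^*(H)}(\log n)^{1/s}$, and they proved this for strictly balanced $H$. In that case the sharp threshold was obtained by Burghart, Heckel, Kaufmann, M\"uller and Pasch~\cite{bhkmp}, building on Kahn's solution of Shamir's problem~\cite{kahn} and on couplings of Riordan~\cite{rio} and Heckel~\cite{hec}.

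We need one further parameter. Let $\cJ_x$ be the set of isomorphism types of atoms at $x$, viewed as graphs rooted at $x$. Write $\aut(J)$ for the number of automorphisms of a rooted graph $J$ that fix the root. A \emph{transversal} is a subset of $\cJ:=\bigcup_x\cJ_x$ that meets every $\cJ_x$. For vertex-balanced $H$ define
$$\kappa=\kappa(H):=\min_{\cT}\sum_{J\in\cT,\ e(J)=s}\frac1{\aut(J)}
\qquad\text{and}\qquad
p_H(r):=\Big(\frac{\log r}{\kappa}\Big)^{1/s}n^{-1/d^*(H)},$$
where the minimum is over the transversals $\cT$ whose members all have at most $s$ edges. Note that $\kappa>0$. If $H$ is strictly balanced then $s=e(H)$ and $\kappa=|H|/|\mathrm{Aut}(H)|$. If $H$ consists of $K_4$ and a further vertex of degree two, then $s=8$ and $\kappa=1/4$.

\subsection{Tilings in randomly perturbed sparse graphs}
Our starting point is the following result.

\begin{thm}[Balogh, Treglown and Wagner~\cite{btw}]\label{btw}
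For every graph $H$ with an edge and every $\alpha>0$ there is a $c>0$ with the following property. If $G$ has $n$ vertices, $\delta(G)\ge\alpha n$ and $p\ge cn^{-1/d^*(H)}$, then a.a.s.~$G\cup G_{n,p}$ has a perfect $H$-tiling.
\end{thm}

Another proof was given by Nenadov and Pehova~\cite{np}. Two questions were raised in~\cite{btw}. The first concerns larger values of $\alpha$, and for cliques it is now settled (see~\cite{hmt,akrt}). The second asks whether the minimum degree can be made sublinear. Lower bounds for sparse $G$ were given in~\cite{chkmm,hmmmp}. The authors of~\cite{hmmmp} noted that the existing methods need $c$ to be polynomial in $1/\alpha$, and that doing better seems as hard as finding perfect tilings in $G_{n,p}$ itself.

If $H$ is not vertex-balanced, then the threshold is $n^{-1/d^*(H)}$ for every sublinear minimum degree, by~\cite{gm} and the example in~\cite[Section~2.1]{btw}. Our main result covers all other graphs $H$.

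\begin{thm}\label{main}
Let $H$ be vertex-balanced and let $\eps>0$. There are constants $C_0=C_0(H)$ and $C=C(H,\eps)$ such that the following holds. Let $1\le r\le n$ and let $G$ be an $n$-vertex graph with
$$\delta(G)\ge n^{1-1/d^*(H)}(\log n)^{C_0}\qquad\text{and}\qquad \Delta(G)\le r\,\delta(G).$$
If $p\ge\max\{Cn^{-1/d^*(H)},(1+\eps)p_H(r)\}$, then a.a.s.~$G\cup G_{n,p}$ has a perfect $H$-tiling.
\end{thm}

Taking $r=1/\alpha$ gives Theorem~\ref{btw} for vertex-balanced $H$, with a constant $c$ that is asymptotically optimal as $\alpha\to0$. Taking $r=1$ shows that density is not needed to save the logarithm. For instance, any regular graph of degree at least $n^{1/3}(\log n)^{C_0}$, together with $G_{n,Cn^{-2/3}}$, a.a.s.~has a perfect triangle-tiling.

In Section~\ref{examples} we show that $1+\eps$ cannot be replaced by $1-\eps$ once $r$ is large, and that the exponent $1-1/d^*(H)$ cannot be lowered. This yields the answer to the question from~\cite{btw}. Call $\hat p$ a \emph{sharp threshold for minimum degree $\delta$} if for every $\eps>0$ we have:
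\begin{itemize}
\item for all $n$-vertex $G$ with $\delta(G)\ge\delta$, a.a.s.~$G\cup G_{n,(1+\eps)\hat p}$ has a perfect $H$-tiling;
\item for some $n$-vertex $G$ with $\delta(G)\ge\delta$, a.a.s.~$G\cup G_{n,(1-\eps)\hat p}$ has none.
\end{itemize}

\begin{thm}\label{sharp}
Let $H$ be vertex-balanced and let $\delta=o(n)$.
\begin{itemize}
\item[(i)] If $\delta\ge n^{1-1/d^*(H)}(\log n)^{C_0}$, then $p_H(n/\delta)$ is a sharp threshold for minimum degree $\delta$.
\item[(ii)] If $\delta=o(np_H(n))$, then $p_H(n)$ is a sharp threshold for minimum degree $\delta$.
\item[(iii)] For all $\delta\ge1$, the threshold has order $n^{-1/d^*(H)}(\log(n/\delta))^{1/s}$.
\end{itemize}
\end{thm}

So in the worst case $G$ is of no help at all until $\delta$ reaches $n^{1-1/d^*(H)}$. The threshold then drops by a factor of $d^*(H)^{1/s}$, and afterwards decreases smoothly. For triangles and $\delta=n^\beta$ it is $(2\log n)^{1/3}n^{-2/3}$ if $\beta\le1/3$, and $(2(1-\beta)\log n)^{1/3}n^{-2/3}$ if $1/3<\beta<1$. We do not determine the leading constant in the polylogarithmic window between (i) and (ii). The case $\delta=0$ of (ii) gives, as a by-product, the threshold predicted in~\cite{jkv}.

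Let $\iota(G)$ be the number of vertices of $G$ that lie in no copy of $H$. Every $H$-tiling misses these vertices. Frieze~\cite{fri} proved that a largest matching in $G_{n,p}$ misses few others. Hahn-Klimroth et al.~\cite{hmmmp} asked whether the same is true for triangles and for other tilings. It is.

\begin{thm}\label{largest}
Let $H$ be vertex-balanced and suppose that $pn^{1/d^*(H)}\to\infty$. Then a.a.s.~$G_{n,p}$ has an $H$-tiling that misses at most $(1+o(1))\,\iota(G_{n,p})+|H|-1$ vertices.
\end{thm}

Our proofs use neither the Regularity lemma nor the theorems of~\cite{jkv,kahn}.

\subsection{Notation}
From now on $H$ is a fixed vertex-balanced graph, $h:=|H|$ and $m:=d^*(H)\ge1$. We usually write $p=Ln^{-1/m}$. Logarithms are natural, and implicit constants depend only on $H$ unless we say otherwise. An \emph{$h$-graph} is an $h$-uniform hypergraph. For a graph $G$, let $\cH(G)$ be the $h$-graph whose edges are the vertex sets of the copies of $H$ in $G$. The \emph{body} of a rooted graph or rooted set is the set of its vertices other than the root. Floors and ceilings are ignored where they play no role.

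Section~\ref{over} contains the extremal examples and a sketch of the proof, and Section~\ref{tools} collects some tools. In Section~\ref{comp} we prove a lemma for completing tilings, and in Section~\ref{fans} we prepare $G_{n,p}$ for its use. The three theorems are proved in Section~\ref{proofs}.

\section{Extremal examples and overview of the proof}\label{over}
\subsection{Two extremal examples}\label{examples}
Both examples rest on the following estimate, in the spirit of~\cite{ruc}, which we prove in Section~\ref{secatoms}.

\begin{lemma}\label{isolated}
For every $\eps>0$ there is an $L_0$ such that if $L_0\le L\le\log^2n$ and $ne^{-(\kappa+\eps)L^s}\to\infty$, then a.a.s.~$\iota(G_{n,p})\ge ne^{-(\kappa+\eps)L^s}$.
\end{lemma}

Fix $0<\eps<1$, let $\delta\ge1$ and suppose that $r\le n/\delta$ is large in terms of $H$ and $\eps$. Take a set $A$ of $\lceil n/r\rceil$ vertices. Form a bipartite graph $G$ by joining every other vertex to $\delta$ vertices of $A$, so that the degrees in $A$ differ by at most one. All degrees of $G$ lie between $\delta$ and $r\delta$. Every edge of $G$ meets $A$, so if $G\cup G_{n,p}$ has a perfect $H$-tiling then $\iota(G_{n,p})\le h|A|\le 2hn/r$. But for $p=(1-\eps)p_H(r)$, Lemma~\ref{isolated} shows that a.a.s.
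$$\iota(G_{n,p})\ge nr^{-1+\eps/2}>2hn/r.$$

Now suppose that $\delta=o(np_H(n))$ and $m>1$. Let $G$ be a random graph with edge probability $\eps p_H(n)/2$. A.a.s.~all its degrees are $(1+o(1))\eps np_H(n)/2\ge\delta$. By Lemma~\ref{isolated}, the union of $G$ with an independent $G_{n,(1-\eps)p_H(n)}$ a.a.s.~has a vertex in no copy of $H$. By averaging, the same holds for some fixed, almost regular $G$ with $\delta(G)\ge\delta$.

\subsection{Overview of the proof of Theorem~\ref{main}}
The deterministic graph may be able to help only about $n/r$ vertices, and $G_{n,p}$ has nearly this many vertices in no copy of $H$. So we must tile almost everything else with random edges alone.

The main new idea is that a random $h$-graph with linearly many edges already acts as an absorber. We show that \emph{every} large set with a perfect matching still has one after the deletion of a typical set of $h$ vertices (Lemma~\ref{allflex}). We then cover the vertices missed by a large tiling one at a time, using copies of $H$ from an independent source. To the absorber, the other vertices of these copies look random, so it can usually release them. Each failure creates a bounded number of new uncovered vertices, and failures are rare enough that the process dies out.

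The independent source consists of \emph{fans}, that is, families of copies of $H$ that meet in a single vertex. All but about $ne^{-\kappa L^s}$ vertices have a fan, and the fans expand. The remaining vertices are covered in advance, each by a copy of $H$ that uses one edge of $G$. Replacing a random edge at a vertex by an edge of $G$ multiplies the number of available copies by about $\delta/np$. This explains the location of the jump.

Several ingredients adapt known ideas. Lemma~\ref{count} combines planting, as used by Mossel, Niles-Weed, Sun and Zadik~\cite{mnsz}, with a form of Luria's bound~\cite{lur} on the number of perfect matchings. Running the random process backwards comes from~\cite{jkv}. The repeated halving in Lemma~\ref{absorber} follows Frankston, Kahn, Narayanan and Park~\cite{fknp}. Random relabelling of an almost spanning structure was exploited in~\cite{bmpp}. Lemma~\ref{online} is a version of an argument of Feldman, Friedman and Pippenger~\cite{ffp}.

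\section{Some useful results}\label{tools}
\subsection{Janson's inequality and independent transversals}
We use the Chernoff bounds (also for hypergeometric variables) and the inequalities of Azuma, Harris and Janson; see~\cite[Chapter~2]{jlr}. To state the last of these, let the elements of a finite set be present independently, and let $X$ count the members of a family $(S_i)$ of non-empty subsets that are entirely present. Let $\mu:=\EE X$. Let $\overline\Delta$ be the sum of $\PP(S_i\cup S_j\text{ is present})$ over the ordered pairs $(i,j)$ with $S_i\cap S_j\ne\emptyset$, including those with $i=j$. Then for $0<\eta<1$,
\begin{equation}\label{janson}
\PP(X=0)\le e^{-\mu^2/\overline\Delta}\qquad\text{and}\qquad\PP(X\le(1-\eta)\mu)\le e^{-\eta^2\mu^2/(2\overline\Delta)}.
\end{equation}

A family $\Phi$ of maps $V(H)\to[n]$ is \emph{partite} if the sets $\{\phi(z):\phi\in\Phi\}$, for $z\in V(H)$, are pairwise disjoint. For such families the first inequality in (\ref{janson}) reads as follows.

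\begin{lemma}\label{partite}
Let $\Phi$ be a non-empty partite family and let $E_0\subseteq E(H)$. Mark each $h$-subset of $[n]$ independently with probability $\rho$. For $T\subseteq V(H)$, let $a(T)$ be the probability that two independent uniformly random members of $\Phi$ agree on precisely $T$, and let $e'(T)$ be the number of edges of $H[T]$ outside $E_0$. Set
$$\Xi:=\frac{a(V(H))}{\rho\,p^{e'(V(H))}}+\sum_{T\ne V(H),\ e'(T)\ge1}\frac{a(T)}{p^{e'(T)}}.$$
With probability at least $1-e^{-1/\Xi}$, some $\phi\in\Phi$ has a marked image and maps $E(H)\setminus E_0$ into $G_{n,p}$. \qed
\end{lemma}

\begin{thm}[Haxell, see~\cite{hax}]\label{haxell}
Let the vertex set of a graph be partitioned into classes $V_i$, $i\in P$. Suppose that no independent set meets every class. Then there are a non-empty $Y\subseteq P$ and a set of at most $2|Y|-2$ vertices that contains a neighbour of every vertex in $\bigcup_{i\in Y}V_i$.
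\end{thm}

\subsection{Tight subgraphs}
For a non-empty subgraph $I\subseteq H$ let $\sigma(I):=|I|-1-e(I)/m$, so that
\begin{equation}\label{slack}
n^{|I|-1}p^{e(I)}=n^{\sigma(I)}L^{e(I)}.
\end{equation}
If $I$ has $j$ components then $\sigma(I)\ge j-1\geq 0$. Call $I$ \emph{tight} if $\sigma(I)=0$; single vertices are tight. Fix $0<\sigma_0\le1$ such that $\sigma(I)\ge\sigma_0$ whenever $I$ is not tight.

Tight subgraphs are connected and induced. If $I$ and $I'$ share a vertex then $\sigma(I\cup I')+\sigma(I\cap I')=\sigma(I)+\sigma(I')$. So if both are tight, then so are their union and intersection. In particular, distinct atoms at $x$ meet only in $x$.

The next lemma is the reason why one edge of $G$ per tile is enough.

\begin{lemma}\label{leaf}
There is an edge $xa$ of $H$ such that every tight subgraph containing $x$, other than the single vertex $x$, also contains $a$.
\end{lemma}
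\begin{proof}
Write $m=i/j$ with $i,j\in\mathbb N$, and replace each edge of $H$ by $j$ parallel edges. Now any $t$ vertices span at most $i(t-1)$ edges. By the theorem of Nash-Williams~\cite{nw}, such a multigraph decomposes into $i$ forests. The vertex set of a tight subgraph $I$ spans exactly $i(|I|-1)$ edges, so each forest induces a spanning tree on $V(I)$. Let $x$ be a leaf of one of the forests and let $a$ be its neighbour there.
\end{proof}

\subsection{Atoms in random graphs}\label{secatoms}
For $\cT\subseteq\cJ$ let $\lambda(\cT):=\sum_{J\in\cT}L^{e(J)}/\aut(J)$. If $L$ is large then every transversal has $\lambda(\cT)\ge\kappa L^s$, and some transversal has $\lambda(\cT)=\kappa L^s+O(L^{s-1})$.

\begin{lemma}\label{atoms}
Let $1\le L\le\log^2n$ and let $R\subseteq X\subseteq[n]$, where $|R|\in\{1,2\}$ and $|X|\le\sqrt n$. Let $\cT_u$ be a transversal for each $u\in R$, and set $\lambda:=\sum_{u\in R}\lambda(\cT_u)$. The probability that no $u\in R$ is the root of a copy in $G_{n,p}$ of a member of $\cT_u$ with body disjoint from $X$ is at most $(1+o(1))e^{-\lambda}$.
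\end{lemma}
\begin{proof}
The expected number of such copies is $\mu=\lambda-o(1)$. Consider two distinct copies whose intersection $I$ has an edge. If they have the same root, then $I$ is a proper subgraph of an atom and contains its root, so $\sigma(I)\ge\sigma_0$. By (\ref{slack}), such pairs contribute $O(L^{2e(H)}n^{-\sigma_0})$ to $\overline\Delta$. If the roots differ then $I$ contains neither root, and the contribution is $O(L^{2e(H)}/n)$. Thus $\overline\Delta=\mu+o(1)$, and (\ref{janson}) applies.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{isolated}]
Take a transversal $\cT$ with $\lambda:=\lambda(\cT)\le(\kappa+\eps/2)L^s$. A vertex that is the root of no copy of a member of $\cT$ lies in no copy of $H$. By Harris' inequality, a given vertex has this property with probability at least $(1-o(1))e^{-\lambda}$. By Lemma~\ref{atoms}, two given vertices both have it with probability at most $(1+o(1))e^{-2\lambda}$. By Chebyshev's inequality, a.a.s.~at least $ne^{-\lambda}/2$ vertices have it.
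\end{proof}

\section{The Completion lemma}\label{comp}
Call an $h$-graph $\cG$ \emph{$y$-responsive} if there is a rule which, given any vertices $v_1,\dots,v_y$ one at a time, builds matchings $M_1\subseteq\dots\subseteq M_y$ in $\cG$ such that $M_t$ depends only on $v_1,\dots,v_t$, covers $v_t$, and has at most $2t$ edges. We refer to the $v_t$ as \emph{requests}. Throughout this section $V$ is a set of $N$ vertices, where $N$ is large in terms of all constants.

\begin{lemma}[Completion lemma]\label{completion}
There is a $C=C(H)$ such that the following holds. Suppose that $h$ divides $N$, that $N^{2/3}\le y\le N/C$ and that $p\ge C\log(N/y)N^{-1/m}$. If $\cG$ is a $y$-responsive $h$-graph on $V$, then $\cG\cup\cH(G_{N,p})$ has a perfect matching with probability at least $1-e^{-y/C}$.
\end{lemma}

\subsection{Flexible sets in random hypergraphs}
Given an $h$-graph on $V$, call $U\subseteq V$ \emph{matchable} if it is the vertex set of a matching. Call $U$ \emph{$\eps$-flexible} if $U\setminus S$ is matchable for all but at most an $\eps$-proportion of the sets $S\in\binom Uh$.

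Let $e_1,e_2,\dots$ be independent uniformly random $h$-subsets of $V$, and let $\cA_t$ consist of $e_1,\dots,e_t$. When counting, we treat repeated edges as distinct.

\begin{lemma}\label{count}
For every $0<\eps<1/2$ there are $d\in\mathbb N$ and $c>0$ such that the following holds. Let $N=hk$, let $M$ be a perfect matching on $V$ and let $dk\le t\le2dk$. With probability at least $1-e^{-ck}$,
\begin{itemize}
\item[(i)] all but at most $\eps t$ of $e_1,\dots,e_t$ lie in a perfect matching of $M\cup\cA_t$;
\item[(ii)] some perfect matching of $M\cup\cA_t$ uses at most $k/4$ edges of $M$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $z$ be the number of perfect matchings of $M\cup\cA_t$. Set $\theta:=t/k$ and $z_0:=(\theta e^{1-h})^k$. By symmetry we may take $M$ to be uniformly random. List the $t+k$ edges in a random order. Relative to a list of $t+k$ independent uniform $h$-sets, this list has density $z/\mu$, where
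$$\mu=\binom{t+k}k\frac{N!}{h!^k}\binom Nh^{-k}\ge\frac{t^k}{k!}\,e^{-N}\ge\frac{z_0}{ek}.$$
Hence $z>e^{-\eps k/2}z_0$ with probability at least $1-ek\,e^{-\eps k/2}$.

Call $e_i$ \emph{late} if it shares two vertices with an edge of $M\cup\cA_{i-1}$. Given the earlier edges, this has probability $O(d/k)$. So with probability at least $1-e^{-k}$ there are at most $k/h^2$ late edges. A pair of vertices lies in at most one edge that is not late. So in this case at most $(1+\binom h2)k/h^2\le k$ edges share two vertices with another edge. We show that this property and the lower bound on $z$ imply (i) and (ii).

Suppose that (i) fails. Then the set $\mathcal B$ of edges lying in perfect matchings has size at most $(1-\eps)t+k$. Build a matching greedily, each time choosing uniformly among the edges of $\mathcal B$ disjoint from those already chosen. Fix a perfect matching $M'$ and order it at random. Let $a_j$ be the number of edges of $\mathcal B$ inside the union of its last $j$ edges. At most $2k$ edges meet fewer than $h$ edges of $M'$, so
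$$\EE a_j\le|\mathcal B|(j/k)^h+2k(j/k)\le j\big((1-\eps)\theta(j/k)^{h-1}+3\big).$$
The greedy process outputs $M'$ with probability $k!\,\EE\prod_ja_j^{-1}$, which is at least $k!/\prod_j\EE a_j$ by Jensen's inequality. These probabilities sum to at most one, so
$$z\le\big((1-\eps)\theta\big)^k\prod_{j=1}^k\big((j/k)^{h-1}+6/d\big).$$
As $d\to\infty$ we have $\int_0^1\log(x^{h-1}+6/d)\,dx\to1-h$. So for large $d$ the product is at most $e^{(1-h+\eps/2)k}$. This gives $z\le e^{-\eps k/2}z_0$, a contradiction.

A perfect matching is determined by its edges outside $M$. So if (ii) fails then $z\le\sum_{j\le3k/4}\binom tj\le(4\theta)^{3k/4}$. For large $d$ this is less than $e^{-k}z_0$, again a contradiction.
\end{proof}

\begin{lemma}\label{oneflex}
For every $0<\eps<1$ there are $d\in\mathbb N$ and $c>0$ such that, if $N=hk$ and $M$ is a perfect matching on $V$, then $V$ is $\eps$-flexible in $M\cup\cA_{2dk}$ with probability at least $1-e^{-ck}$.
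\end{lemma}
\begin{proof}
Take $d$ from Lemma~\ref{count} with input $\eps/4$, and set $T:=dk$. For $T<t\le2T$, let $\xi_t$ indicate that $V\setminus e_t$ is not matchable in $M\cup\cA_{t-1}$. Equivalently, $e_t$ lies in no perfect matching of $M\cup\cA_t$. We estimate $\sum_t\xi_t$ in two ways.

Let $\alpha_t$ be the expectation of $\xi_t$ given $e_1,\dots,e_{t-1}$. This is the proportion of $h$-sets $S$ for which $V\setminus S$ is not matchable in $M\cup\cA_{t-1}$. It does not increase with $t$.

Let $\beta_t$ be the expectation of $\xi_t$ given the unordered multiset $\{e_1,\dots,e_t\}$ and the sequence $e_{t+1},\dots,e_{2T}$. This is the proportion of $e_1,\dots,e_t$ that lie in no perfect matching of $M\cup\cA_t$.

The variables $\xi_t-\alpha_t$ are martingale differences, and so are the variables $\xi_t-\beta_t$ when time is reversed. By Azuma's inequality and Lemma~\ref{count}(i), the following hold outside an event of probability exponentially small in $k$: both sums of differences have absolute value at most $\eps T/4$, and $\beta_t\le\eps/4$ for all $t$. Then $T\alpha_{2T}\le\sum_t\alpha_t\le\eps T$, as required.
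\end{proof}

The exponential bound lets us treat all matchable sets at once. The point is that $CN$ edges form only $e^{O(N\log C)}$ matchings.

\begin{lemma}\label{allflex}
For every $0<\eps<1$ there is a $C\in\mathbb N$ such that the following holds for each matching $M_0$ on $V$. With probability at least $1-e^{-N}$, every matchable set of size at least $N/2$ in $M_0\cup\cA_{CN}$ is $\eps$-flexible.
\end{lemma}
\begin{proof}
A matching is specified by a subset of $M_0$ and a set of at most $N$ indices in $[CN]$. There are at most $(2eC)^N$ specifications. Fix one, and condition on the edges $e_i$ that it involves. Suppose that it gives a matching $M$ with vertex set $U$, where $|U|\ge N/2$.

Take $d$ from Lemma~\ref{oneflex} and let $C':=3^h\cdot 2d$. From the other random edges form $\lfloor(C-1)/C'\rfloor$ disjoint batches of size $C'N$. Each edge lies inside $U$ with probability at least $3^{-h}$, and is then uniform in $\binom Uh$. By the Chernoff bound and Lemma~\ref{oneflex}, $M$ together with one batch makes $U$ $\eps$-flexible with probability at least $1-e^{-c'N}$, where $c'>0$ does not depend on $C$. The batches are independent. So the lemma fails with probability at most $(2eC)^Ne^{-c'N\lfloor(C-1)/C'\rfloor}$, which is at most $e^{-N}$ for large $C$.
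\end{proof}

\subsection{From hypergraphs to graphs}
Copies of $H$ in $G_{N,p}$ can be strongly correlated. However, exponentially likely properties can be transferred without a coupling.

\begin{lemma}\label{transfer}
For all $C\ge1$ and $0<c\le1$ there is a $C'$ such that the following holds. Let $\mathcal P$ be an increasing family of $h$-graphs on $V$ with $\PP(\cA_{CN}\notin\mathcal P)\le e^{-cN}$. If $p\ge C'N^{-1/m}$, then $\PP(\cH(G_{N,p})\notin\mathcal P)\le e^{-cN/2}$.
\end{lemma}
\begin{proof}
Let $W:=G_{N,p}$, let $X$ count the copies of $H$ in $W$, and set $\mu:=\EE X$ and $\eta:=c/(8C)$. Every $I\subseteq H$ with an edge satisfies $N^{|I|}p^{e(I)}\ge C'N$. So for large $C'$, (\ref{janson}) gives $\PP(X\le(1-\eta)\mu)\le e^{-N}$.

Let $Q_1,Q_2,\dots$ be independent uniformly random copies of $H$ in the complete graph on $V$. The law of $W\cup Q_1$ has density $X/\mu$ with respect to that of $W$. So any function $f$ from graphs to $[0,1]$ satisfies
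$$\EE f(W\cup Q_1)\ge(1-\eta)\big(\EE f(W)-e^{-N}\big).$$
Let $q_t:=\PP(\cH(W\cup Q_1\cup\dots\cup Q_t)\notin\mathcal P)$. Applying the inequality with $Q_2,\dots,Q_{t+1}$ fixed gives $q_t\le q_{t+1}/(1-\eta)+e^{-N}$. The sets $V(Q_i)$ are independent uniform $h$-sets, so $q_{CN}\le e^{-cN}$. Hence
$$q_0\le(1-\eta)^{-CN}\big(e^{-cN}+CNe^{-N}\big)\le e^{-cN/2}.\qedhere$$
\end{proof}

\begin{lemma}\label{absorber}
For every $0<\eps<1$ there is a $C$ such that the following holds. Suppose that $h$ divides $N$, that $\sqrt N\le f\le N/2$ and that $p\ge C\log(N/f)N^{-1/m}$. With probability at least $1-e^{-f/C}$ there is an $h$-graph $\cA\subseteq\cH(G_{N,p})$ in which
\begin{itemize}
\item[(i)] some matchable set has at least $N-f$ vertices;
\item[(ii)] every matchable set of size at least $N/2$ is $\eps$-flexible.
\end{itemize}
\end{lemma}
\begin{proof}
We use at most $\lceil\log_2(N/f)\rceil+1$ independent random graphs, each with edge probability $C'N^{-1/m}$, where $C'$ is a large constant. Start with any perfect matching $M$ of the complete $h$-graph on $V$, and call all its edges \emph{fake}.

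While $M$ has $F>f/h$ fake edges, expose a new random graph $W$. By Lemmas~\ref{count}(ii) and~\ref{transfer}, with probability $1-e^{-\Omega(N)}$ there is a perfect matching $M'$ such that $M'\setminus\cH(W)$ is a subset of $M$ of size at most $|M|/4$. Apply a uniformly random automorphism of $M$ to both $W$ and $M'$. This preserves the law of $W$, and makes $M'\setminus\cH(W)$ a uniformly random subset of $M$ of its size. So with probability $1-e^{-\Omega(F)}$ this subset contains at most $F/2$ fake edges. Replace $M$ by $M'$, with only these edges remaining fake.

After at most $\lceil\log_2(N/f)\rceil$ rounds, the edges that are not fake form a matching $M_0$ that misses at most $f$ vertices. Let $\mathcal P$ consist of the $h$-graphs that contain some $\cA'$ for which $\cA:=M_0\cup\cA'$ satisfies (ii). This family is increasing. So Lemmas~\ref{allflex} and~\ref{transfer} show that the last random graph supplies such an $\cA'$ with probability at least $1-e^{-N/2}$. The total failure probability is $O(\log N)e^{-\Omega(f)}$.
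\end{proof}

\subsection{Proof of the Completion lemma}
Set $\eps:=1/(50h^2)$ and $f:=\lfloor y/(2h^2)\rfloor$. Generate the random graph on a copy $V'$ of $V$, and move it to $V$ by an independent uniformly random bijection $\pi:V'\to V$. By Lemma~\ref{absorber}, we may fix an $h$-graph $\cA$ on $V'$ with properties (i) and (ii). It suffices to show that $\cG\cup\pi(\cA)$ has a perfect matching with probability at least $1-2^{-f}$.

We expose $\pi$ gradually. We maintain the matching $M\subseteq\cG$ built by the rule, a matchable set $U$ of $\cA$, and the set $E\subseteq V'$ on which $\pi$ has been exposed. These will always satisfy
$$E\cap U=\emptyset\qquad\text{and}\qquad\pi(E)\subseteq V(M).$$
Initially $M$ and $E$ are empty and $|U|\ge N-f$. The vertices of $V(M)\setminus\pi(E)$ are \emph{pending}, and those of $V'\setminus(U\cup E)$ are \emph{holes}. Repeat the following steps.
\begin{itemize}
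\item If at least $h$ vertices are pending, perform a \emph{test}: choose $h$ of them and expose their preimages, which form a set $S$. If $S\subseteq U$ and $U\setminus S$ is matchable, replace $U$ by $U\setminus S$. Otherwise the test \emph{fails}. In that case take a perfect matching of $\cA[U]$, and delete from $U$ those of its edges that meet $S$.
\item If fewer than $h$ vertices are pending and there is a hole $w$, expose $\pi(w)$ and request it.
\end{itemize}
Stop when neither step applies, or when $f$ tests have failed. Each step enlarges $E$, so the process ends.

A failure creates at most $h^2$ holes and a request uses up one hole. So there are at most $(1+h^2)f\le y$ requests, and the rule can answer all of them. Moreover $|M|\le4h^2f\le2y$. Hence there are at most $4h^2f$ tests, and $|V'\setminus U|\le3hy$ throughout.

Given the history, the set $S$ in a test is a uniformly random $h$-subset of $V'\setminus E$. As $y\le N/C$, it lies inside $U$ with probability at least $1-\eps$, and it is then uniform in $\binom Uh$. By (ii), the test fails with probability at most $2\eps$. So $f$ tests fail with probability at most
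$$\binom{4h^2f}f(2\eps)^f\le(8eh^2\eps)^f\le2^{-f}.$$

Otherwise we end with no holes and fewer than $h$ pending vertices. The number of pending vertices is then $|V(M)|-(N-|U|)$. This is divisible by $h$, and so it is zero. Thus $V(M)$ and $\pi(U)$ partition $V$, which gives the perfect matching. \qed

\subsection{Expanding fans}
Fix $D:=3\cdot2^{h+7}h$ and $b:=D(h-1)+1$. A \emph{fan} at a vertex $v$ of an $h$-graph is a set of $D$ edges, any two of which meet precisely in $v$. These edges, rooted at $v$, are its \emph{petals}. When a fan at $v$ has been chosen we write $F(v)$ for its vertex set, so $|F(v)|=b$. We also set $F(Y):=\bigcup_{v\in Y}F(v)$.

\begin{lemma}\label{online}
Let $\cK$ be an $h$-graph on $[n]$ and let $Z\subseteq[n]$. Suppose that a fan has been chosen at each vertex outside $Z$, and that $|F(Y)\setminus Z|\ge(b-D/8)|Y|$ for all $Y\subseteq[n]\setminus Z$ with $|Y|\le3y$. Then $\cK-Z$ is $y$-responsive.
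\end{lemma}
\begin{proof}
For such sets $Y$ define $g(Y):=(b-D/4)|Y|-|F(Y)\setminus Z|$. Then $g(Y)\le-D|Y|/8$, and adding a vertex to $Y$ lowers $g$ by at most $D/4$. Let $A_0:=\emptyset$. On the request $v_t$, let $A_t$ maximise $g$ among the sets of this kind that contain $A_{t-1}\cup\{v_t\}$. By induction $g(A_t)\ge-tD/4$, and so $|A_t|\le2t$. In particular $A_t$ is defined for all $t\le y$.

We build $M_t$ so that $A_t\subseteq V(M_t)\subseteq F(A_t)\setminus Z$ and $|M_t|\le|A_t|$. Let $X:=Z\cup F(A_{t-1})$, and consider a non-empty $Y\subseteq A_t\setminus A_{t-1}$. We have $g(A_{t-1}\cup Y)\le g(A_{t-1})$ by maximality (or, if $t=1$, because $g\le0$). This means that $|F(Y)\setminus X|\ge(b-D/4)|Y|$. So the number of vertices outside $X$ that lie in exactly one of the sets $F(u)$, $u\in Y$, is at least
$$2|F(Y)\setminus X|-b|Y|\ge(b-D/2)|Y|.$$
Hence some $u\in Y$ has a petal whose body avoids $X\cup F(Y\setminus\{u\})$.

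Removing such vertices one by one, we can order $A_t\setminus A_{t-1}$ as $u_1,u_2,\dots$ so that each $u_i$ has a petal whose body avoids $X\cup F(\{u_1,\dots,u_{i-1}\})$. Starting from $M_{t-1}$, go through the $u_i$ in order, and add this petal whenever $u_i$ is still uncovered. The result is the required matching $M_t$.
\end{proof}

\section{Fans in random graphs}\label{fans}
In this section $0<\eps<\kappa/10$ is fixed and $p=Ln^{-1/m}$, where $L_0\le L\le\log^2n$ and $L_0$ is large in terms of $H$ and $\eps$. Set $\eta:=L^{-1/3}$. Write $\Gamma:=G_{n,p}$ as the union of independent random graphs $G_1$, $G_2$ and $G_3$, with edge probabilities $(1-2\eta)p$, $\eta p$ and at least $\eta p$ respectively.

If $H$ is not tight then a typical vertex lies in polynomially many copies of $H$, so we thin these out. Mark each $h$-subset of $[n]$ independently with probability $\rho:=\min\{1,L^{2s}n^{-\sigma(H)}\}$. Let $\cK$ consist of the marked edges of $\cH(G_1\cup G_2)$, and let $\cK^+\supseteq\cK$ consist of the marked edges of $\cH(\Gamma)$. Set $\Lambda:=L^{2s+e(H)}$. By (\ref{slack}), every non-empty $I\subseteq H$ satisfies
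\begin{equation}\label{ext}
\rho\,n^{h-|I|}p^{e(H)-e(I)}\le\Lambda n^{-\sigma(I)}.
\end{equation}

\subsection{Most vertices have fans}
Call a vertex \emph{poor} if it has no fan in $\cK$.

\begin{lemma}\label{poor}
If $|R|\in\{1,2\}$, then all vertices of $R$ are poor with probability at most $e^{-(\kappa-\eps)|R|L^s}$.
\end{lemma}
\begin{proof}
Let $q:=\lceil L^{s-1/3}\rceil$. Call $J\in\cJ$ \emph{scarce at $v$} if $G_1$ does not contain $q$ copies of $J$ rooted at $v$ with disjoint bodies. Call $v$ \emph{deficient} if the types that are scarce at $v$ form a transversal.

Fix a transversal $\cT_u$ for each $u\in R$; there are $O(1)$ choices. Let $\lambda:=\sum_{u\in R}\lambda(\cT_u)$, computed with $(1-2\eta)L$ in place of $L$. So $\lambda\ge|R|\kappa(1-2\eta)^sL^s$. Suppose that for each $u\in R$ all members of $\cT_u$ are scarce at $u$. Take a maximal family of copies in $G_1$ of these types, with the corresponding roots, whose bodies are disjoint from each other and from $R$. It has at most $j_0:=2|\cJ|q$ members. The maximality of a given family depends only on edges that avoid its bodies, and so is independent of its presence. By Lemma~\ref{atoms}, our supposition therefore has probability at most
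$$\sum_{j\le j_0}\frac{\lambda^j}{j!}\cdot2e^{-\lambda}\le2(e\lambda/j_0)^{j_0}e^{-\lambda}.$$
Since $j_0/\lambda=O(L^{-1/3})$, all vertices of $R$ are deficient with probability at most $e^{-(\kappa-\eps/2)|R|L^s}$.

Now condition on $G_1$, and suppose that $v$ is not deficient. It suffices to show that $v$ is poor with probability $e^{-\Omega(L^{s+1/3})}$. There is an $x\in V(H)$ such that none of the atoms $J_1,\dots,J_l$ at $x$ is scarce at $v$. Let $J^*$ be their union. For each of $D$ prospective petals, greedily reserve $\Omega(q)$ copies of each $J_i$ rooted at $v$. Also reserve a set of $\Omega(n)$ vertices for each $z\in V(H)\setminus V(J^*)$. Do this so that all the bodies and sets, over all petals, are disjoint and avoid $v$. If $H=J^*$ then $\rho=1$ and we already have a fan. Otherwise $H$ has an edge outside $J^*$, as it has no isolated vertices.

Consider one petal. Let $\Phi$ consist of the maps that send each $J_i$ to one of its reserved copies (by a fixed isomorphism) and each other vertex into its reserved set. Apply Lemma~\ref{partite} to $G_2$ with $E_0:=E(J^*)$. If $a(T)>0$, then $T$ consists of $x$, the bodies of some $i$ atoms, and some $j$ other vertices. Unions of atoms at $x$ are tight, so $\sigma(H[T])=j-e'(T)/m$. Thus
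$$\frac{a(T)}{(\eta p)^{e'(T)}}=O\big(q^{-i}n^{-\sigma(H[T])}(\eta L)^{-e'(T)}\big).$$
Suppose that $e'(T)\ge1$. If $i\ge1$ then this is $O(1/(q\eta L))$. If $i=0$ then $H[T]$ contains no atom at $x$, so it is not tight, and we obtain $O(n^{-\sigma_0})$. As $\rho n^{\sigma(H)}\ge1$, the first term of $\Xi$ is also $O(1/(q\eta L))$. So $\Xi=O(L^{-s-1/3})$, and a union bound over the $D$ petals completes the proof.
\end{proof}

\begin{lemma}\label{moments}
There is a $C_1=C_1(H)$ such that the following holds for all $v\in[n]$ and $j\in\mathbb N$. Consider the sequences $Q_1,\dots,Q_j$ of copies of $H$ in $\Gamma$ with marked vertex sets, in which each $Q_i$ contains $v$ or meets an earlier copy. Their expected number is at most $(C_1j^h\Lambda)^j$.
\end{lemma}
\begin{proof}
We sum over the copies in order. There are at most $j\,h!$ choices of $Q_i$ with the same vertex set as an earlier copy. For any other choice the mark is new. Let $I$ be the subgraph of $Q_i$ induced by its vertices in $\{v\}\cup V(Q_1\cup\dots\cup Q_{i-1})$. It can be chosen and placed in $O(j^h)$ ways. All edges outside $I$ are new, so by (\ref{ext}) the rest of $Q_i$ contributes a factor of at most $\Lambda$.
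\end{proof}

Let $j:=\lceil L^{s+1}\rceil$, and fix $K=K(H)$ with $L^K\ge eC_1j^h\Lambda$. Write $\deg(v)$ for the degree of $v$ in $\cK$. Call $v$ \emph{light} if $\deg(v)\le L^K$, and \emph{heavy} otherwise. A fan is \emph{light} if all its vertices are. Call a vertex \emph{bad} if it has no light fan in $\cK$.

\begin{lemma}\label{bad}
The expected number of bad vertices that are not poor is at most $ne^{-2\kappa L^s}$. A.a.s.~there are at most $ne^{-(\kappa-2\eps)L^s}$ bad vertices.
\end{lemma}
\begin{proof}
A bad vertex that is not poor lies in an edge of $\cK$ containing a heavy vertex. By Lemma~\ref{moments}, the expected number of such vertices is at most
$$h\sum_v\EE\big[\deg(v)\mathbf 1_{\{v\text{ heavy}\}}\big]\le hnL^{K(1-j)}(C_1j^h\Lambda)^j\le hnL^Ke^{-j}\le ne^{-2\kappa L^s}.$$
So by Lemma~\ref{poor}, the number $X$ of bad vertices satisfies $\EE X\le2ne^{-(\kappa-\eps)L^s}$. If $e^{\kappa L^s}>n^{1/4}$, then Markov's inequality completes the proof.

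Otherwise we use Chebyshev's inequality, for which it suffices to show that $\operatorname{Var}X\le nL^{O(1)}$. For each mark and each edge of $G_1\cup G_2$, consider the change in $X$ caused by deleting it. By the Efron--Stein inequality~\cite[Theorem~3.1]{blm}, $\operatorname{Var}X$ is at most the expected sum of the squares of these changes.

At most $h\deg(v)$ of the edges and marked sets containing $v$ affect $\cK$. Deleting one of them removes only edges of $\cK$ that contain $v$, and these span a set $S$ of at most $h\deg(v)$ vertices. A vertex outside $S$ can change status only if it shares an edge with a vertex of $S$ that is light after the deletion. So $X$ changes by $O(L^K\deg(v))$. Hence $\operatorname{Var}X=O(L^{2K})\sum_v\EE\deg(v)^3\le nL^{O(1)}$, by Lemma~\ref{moments}.
\end{proof}

\subsection{Light fans expand}
Choose a light fan at each vertex that is not bad, in a way that depends only on $\cK$.

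\begin{lemma}\label{expand}
There is a $K'=K'(H)\ge1$ such that a.a.s.~every set $Y$ of at most $n/L^{K'}$ vertices, none of them bad, satisfies $|F(Y)|\ge(b-D/64)|Y|$.
\end{lemma}
\begin{proof}
Suppose that $Y$ violates the inequality, and let $y:=|Y|$. In a list of petals, call a petal \emph{repeating} if its body meets an earlier body. We first find a list of petals of the fans at $Y$, sorted by root, such that
\begin{equation}\label{list}
\text{no listed body contains a listed root, and at least $2y$ petals are repeating.}
\end{equation}

Let $\nu$ be the number of the $Dy$ petals whose bodies meet $Y$. Suppose first that $\nu\le Dy/(128h)$, and list all the other petals. If $\nu'$ of them are repeating then $|F(Y)|\ge by-(h-1)(\nu+\nu')$. So $\nu'\ge Dy/(128h)\ge2y$.

Now suppose that $\nu>Dy/(128h)$. A uniformly random subset of $Y$ meets a given petal in precisely its root with probability at least $2^{-h}$. So for some $Y'\subseteq Y$, at least $2^{-h}\nu\ge3y$ of the $\nu$ petals meet $Y'$ in precisely their root. List these. The bodies of those that are not repeating are disjoint and meet $Y$, so there are at most $y$ of them. This gives (\ref{list}).

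Choose a copy of $H$ in $G_1\cup G_2$ on each listed petal. We bound the expected number of the resulting lists of copies. There are at most $\binom ny(D+1)^y2^{Dy}$ choices for $Y$, for the number of petals at each root, and for the positions of the repeating petals. Now sum over the copies in order. The petals are distinct sets, so each has a new mark. The edges of a copy at its root are also new, by (\ref{list}) and because petals with the same root have disjoint bodies. So by (\ref{ext}), a petal that is not repeating contributes a factor of $O(\Lambda)$.

For a repeating petal, let $I$ be the intersection of its copy, minus the root, with the union of the earlier copies. Suppose that $I$ has $i\ge1$ components. The union has at most $hDy$ vertices, and it has maximum degree at most $hL^K$ because the fans are light. So $I$ can be chosen and placed in at most $y^iL^{O(1)}$ ways. By (\ref{ext}), the rest of the copy contributes
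$$\rho\,n^{h-1-|I|}p^{e(H)-e(I)}\le\Lambda n^{-1-\sigma(I)}\le\Lambda n^{-i}.$$
So a repeating petal contributes a factor of at most $L^{O(1)}y/n$.

The expected number of lists is therefore at most $(en/y)^yL^{O(y)}(y/n)^{2y}\le(L^{K'-1}y/n)^y$, for a suitable $K'$. The sum of this over $1\le y\le n/L^{K'}$ is $o(1)$.
\end{proof}

Suppose that the conclusion of Lemma~\ref{expand} holds, and let $S$ be a set of at most $n/L^{K'}$ vertices. Starting from $S$, repeatedly add any vertex whose chosen fan has more than $D/32$ vertices in the current set. Denote the result by $\cl(S)$. Then
\begin{equation}\label{closure}
|\cl(S)|\le2|S|,\qquad\text{and}\qquad|F(v)\cap\cl(S)|\le D/32\ \text{ if $v\notin\cl(S)$ is not bad}.
\end{equation}
Indeed, if $S\neq\emptyset$ and at least $|S|$ vertices were added, then the set $Y$ of the first $|S|$ of them would satisfy $|F(Y)|\le|S|+(b-D/32)|Y|<(b-D/64)|Y|$.

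Call $Z\subseteq[n]$ \emph{admissible} if it contains every bad vertex, $|Z|\le n/L^{K'+1}$, $h$ divides $n-|Z|$, and $|F(v)\cap Z|\le D/16$ for all $v\notin Z$.

\begin{thm}\label{robust}
A.a.s.~$\Gamma-Z$ has a perfect $H$-tiling for every admissible set $Z$.
\end{thm}
\begin{proof}
Condition on $G_1$, $G_2$ and the marks, assuming the conclusion of Lemma~\ref{expand}. This determines the admissible sets. Let $y:=\lfloor n/(3L^{K'})\rfloor$ and let $Z$ be admissible. As $D/64+D/16\le D/8$, Lemma~\ref{online} shows that $\cK-Z$ is $y$-responsive.

The edge probability of $G_3$ is at least $L^{2/3}n^{-1/m}$, whereas $\log(n/y)=O(\log L)$. So the Completion lemma applies to $\cK-Z$ and $G_3-Z$. It gives a perfect $H$-tiling of $\Gamma-Z$ with probability $1-e^{-\Omega(y)}$. There are at most $\exp(O(y\log L/L))$ admissible sets, so a union bound completes the proof.
\end{proof}

\section{Proofs of the main results}\label{proofs}
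\subsection{Proof of Theorem~\ref{main}}
Let $C_0:=2K+6$ and $\delta:=\delta(G)$. We may assume that $p=L_*n^{-1/m}$, where $L_*:=\max\{C,(1+\eps)(\log r/\kappa)^{1/s}\}$. Choose $0<\gamma<\min\{\kappa,1\}/10$ with $(\kappa-2\gamma)(1-2\gamma)^s(1+\eps)^s\ge\kappa$, and let $C$ be large in terms of $H$ and $\gamma$. Set $L:=(1-2\gamma)L_*$, so that $L\le\log^2n$ and $(\kappa-2\gamma)L^s\ge\log r$. We may regard $G_{n,p}$ as containing independent random graphs $\Gamma$, $G_4$ and $G_5$, with edge probabilities $Ln^{-1/m}$, $p'$ and $p'$, where $p':=\gamma Ln^{-1/m}$.

Apply Section~\ref{fans} to $\Gamma$, with $\gamma/2$ in place of $\eps$. Assume that the conclusions of Lemmas~\ref{bad} and~\ref{expand} and of Theorem~\ref{robust} hold. Let $P:=\cl(P_0)$, where $P_0$ is the set of bad vertices. By (\ref{closure}),
\begin{equation}\label{Psize}
|P|\le2ne^{-(\kappa-\gamma)L^s}\le2e^{-\gamma L^s}n/r.
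\end{equation}
We will cover $P$ by an $H$-tiling whose vertex set is admissible.

Let $xa$ be the edge given by Lemma~\ref{leaf}. Let $B$ be the largest tight subgraph of $H$ that contains $a$ but not $x$; it may be a single vertex.

\begin{claim}\label{prep}
A.a.s.~there are a set $A$ of $n/(4h)$ vertices and disjoint copies $B_w$ $(w\in A)$ of $B$ in $G_4-P$, with $w$ playing the role of $a$ in $B_w$, such that every vertex has, in $G$,
\begin{itemize}
\item[(i)] at most $\delta/L^{K+2}$ neighbours in $P$;
\item[(ii)] at least $\delta':=\delta/(10h)$ neighbours in $A$.
\end{itemize}
\end{claim}
\begin{proof}
Apply a uniformly random permutation of $[n]$ to $\Gamma$, its fans and $P$. This does not change the law of $\Gamma$, so we may assume that $P$ is a uniformly random set of its size. By (\ref{Psize}), the expected number of neighbours of a given vertex in $P$ is at most $2e^{-\gamma L^s}\delta\le\delta/(7L^{K+2})$. Since $\delta/L^{K+2}\ge\log^2n$, the Chernoff bound gives (i).

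By Lemma~\ref{absorber}(i) with $f=n/2$, a.a.s.~$G_4$ has $n/(2h)$ disjoint copies of $H$. At least $n/(4h)$ of them avoid $P$, and they provide the copies $B_w$. By symmetry we may take $A$ to be a uniformly random subset of $[n]\setminus P$ of its size. Every vertex has at least $0.9\delta$ neighbours outside $P$, so the Chernoff bound gives (ii).
\end{proof}

Fix such an outcome. For each $v\in P$ fix a set $A_v$ of $\delta'$ neighbours of $v$ in $A$. A \emph{tile at} $v\in P$ is a copy of $H$ in $G\cup G_4\cup G_5$, rooted at $v$, whose body avoids $P$.

For $S\subseteq[n]$, let $S^+$ be the union of $S$ and all the sets $F(w)$ that meet $S$. The chosen fans are light, so each vertex lies in at most $hL^K$ of the sets $F(w)$. Hence $|S^+|\le(1+bhL^K)|S|$.

\begin{claim}\label{tiles}
A.a.s., for every non-empty $Y\subseteq P$ and every set $S$ of at most $2h|Y|$ vertices, some vertex of $Y$ has a tile whose body avoids $S^+$.
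\end{claim}
\begin{proof}
Fix $Y$ and $S$, and let $y:=|Y|$. Then $|S^+|\le L^{K+1}y$, so $|P\cup S^+|\le n/2$ by (\ref{Psize}). Let $\Pi$ be the set of pairs $(v,w)$ such that $v\in Y$, $w\in A_v$ and $B_w$ avoids $S^+$. At most $|S^+|$ of the $B_w$ meet $S^+$, so Claim~\ref{prep}(i) gives
$$|\Pi|\ge\delta'y-L^{K+1}y\cdot\delta/L^{K+2}\ge\delta'y/2.$$
Moreover, each $v$ and each $w$ occurs in at most $\delta'$ of these pairs.

Assign to the vertices of $H$ outside $V(B)\cup\{x\}$ disjoint sets of size $\Omega(n)$ that avoid $P$, $S^+$ and all the $B_w$. Let $\Phi$ consist of the maps that send $x$ to $v$ and $B$ to $B_w$ (by a fixed isomorphism) for some $(v,w)\in\Pi$, and send each other vertex into its set. This family is partite, and its members map $E_0:=E(B)\cup\{xa\}$ into $G\cup G_4$. Apply Lemma~\ref{partite} to $G_5$ with $\rho=1$.

Let $T$ contribute to $\Xi$. It contains all or none of $V(B)$. Let $j$ be the number of its vertices outside $V(B)\cup\{x\}$, and write $I:=H[T]$ and $e':=e'(T)$. Note that $n^j(p')^{e'}=n^{j-e'/m}(\gamma L)^{e'}$. There are three cases.
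\begin{itemize}
\item $T$ contains neither $x$ nor $V(B)$. Then $a(T)=O(n^{-j})$ and $j-e'/m=1+\sigma(I)\ge1$. The contribution is $O(1/(\gamma Ln))$.
\item $T$ contains exactly one of $x$ and $V(B)$. Then $a(T)=O(y^{-1}n^{-j})$ and $j-e'/m=\sigma(I)$. As $e'\ge1$, the graph $I$ is not tight: this follows from Lemma~\ref{leaf} if $x\in T$, and from the maximality of $B$ otherwise. The contribution is $O(y^{-1}n^{-\sigma_0})$.
\item $T$ contains both. Then $a(T)=O((\delta y)^{-1}n^{-j})$. Also $\sigma(I)=j+1-(e'+1)/m$, so $j-e'/m\ge1/m-1$. The contribution is $O(n^{1-1/m}/(\delta y))=O(1/(y\log^2n))$.
\end{itemize}
So the claim fails for $(Y,S)$ with probability at most $e^{-\Omega(\gamma Ln)}+e^{-\Omega(y\log^2n)}$. There are at most $4^n$ pairs $(Y,S)$ in total, and at most $(n+1)^{3hy}$ with $|Y|=y$. As $\gamma L$ is large, a union bound proves the claim.
\end{proof}

Form an auxiliary graph on the tiles, with one class for each $v\in P$. Join two tiles if their bodies intersect, or if both bodies meet the same set $F(w)$. Consider a non-empty $Y\subseteq P$ and any set of at most $2|Y|-2$ tiles, and let $S$ be the union of their bodies. Claim~\ref{tiles} gives a tile at a vertex of $Y$ that is joined to none of them. So by Theorem~\ref{haxell} we can choose a tile at each vertex of $P$ so that no two are joined.

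These tiles form an $H$-tiling. Its vertex set $Z$ contains $P$ and has size $h|P|\le n/L^{K'+1}$. Each $F(v)$ meets at most one of the bodies. So (\ref{closure}) gives $|F(v)\cap Z|\le D/32+h\le D/16$ for all $v\notin Z$. Thus $Z$ is admissible, and Theorem~\ref{robust} provides a perfect $H$-tiling of $\Gamma-Z$. Together, the two tilings cover every vertex. \qed

\subsection{Proof of Theorem~\ref{sharp}}
Part (i) follows from Theorem~\ref{main} and the first example of Section~\ref{examples}, both with $r=n/\delta$.

Suppose that $p=(1+\eps)p_H(n)$. By Lemma~\ref{bad}, applied with a sufficiently small constant in place of $\eps$, a.a.s.~there are no bad vertices. Then $\emptyset$ is admissible, so $G_{n,p}$ itself a.a.s.~has a perfect $H$-tiling by Theorem~\ref{robust}. This is the upper bound in (ii). If $m>1$, the second example gives the lower bound. If $m=1$ then $\delta=o(\log n)$, and the first example gives it, with $\delta+1$ in place of $\delta$ and $r=n/(\delta+1)$.

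The lower bound in (iii) again comes from the first example. If (i) does not apply then $p_H(n)=O(p_H(n/\delta))$, so the previous paragraph gives the upper bound. \qed

\subsection{Proof of Theorem~\ref{largest}}
Here $L\to\infty$, and $n$ need not be divisible by $h$. If $L=\log^2n$ then a.a.s.~$\iota(G_{n,p})=0$, by Lemma~\ref{poor}. So by monotonicity we may assume that $L\le\log^2n$. We use Section~\ref{fans} with $\eps:=\kappa/20$.

Two vertices are \emph{close} if they are joined by a chain of at most four edges of $\cK^+$ in which consecutive edges intersect. A poor vertex is \emph{lonely} if it is close to no other poor vertex. Let $S_1$ be the set of bad vertices that are not lonely. Let $S_2$ be the set of vertices that lie in a copy of $H$ in $\Gamma$ but in no edge of $\cK^+$.

\begin{claim}\label{errors}
A.a.s.~$|S_1|+|S_2|\le o(1)\cdot\iota(\Gamma)$.
\end{claim}
\begin{proof}
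Being poor is a decreasing event and being close is an increasing event. By Lemma~\ref{moments}, the expected number of close pairs is at most $nL^{O(1)}$. So Harris' inequality and Lemmas~\ref{poor} and~\ref{bad} give $\EE|S_1|\le nL^{O(1)}e^{-1.9\kappa L^s}$.

If $\rho=1$ then $S_2$ is empty. Otherwise $H$ is not tight and $\rho n^{\sigma(H)}=L^{2s}$. Each vertex of $S_2$ lies in an embedding into $\Gamma$ of some maximal tight subgraph $J\subseteq H$ that does not extend to a copy of $H$ with a marked vertex set. The expected number of embeddings of $J$ is at most $nL^{e(J)}$. Fix one, assign disjoint sets of $\Omega(n)$ further vertices to the vertices of $H$ outside $J$, and apply Lemma~\ref{partite} with $E_0:=E(J)$. The first term of $\Xi$ is $O(L^{-2s})$. The others are $O(n^{-\sigma_0})$, by the maximality of $J$. So $\EE|S_2|\le nL^{O(1)}e^{-\Omega(L^{2s})}$.

By Markov's inequality, a.a.s.~$|S_1|+|S_2|\le ne^{-1.7\kappa L^s}$. If this bound is less than one then both sets are empty. Otherwise $ne^{-1.1\kappa L^s}\to\infty$, and Lemma~\ref{isolated} shows that a.a.s.~$\iota(\Gamma)\ge ne^{-1.1\kappa L^s}$.
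\end{proof}

For each lonely vertex $v$, let $Q_v$ be an edge of $\cK^+$ containing $v$ if there is one, and let $Q_v:=\{v\}$ otherwise. No two lonely vertices are close. So the sets $Q_v$ are disjoint, and each $F(w)$ meets at most one of them. Let $Z$ consist of all the $Q_v$, the set $\cl(S_1)$, and at most $h-1$ further vertices chosen so that $h$ divides $n-|Z|$.

The set $Z$ contains every bad vertex, and $|Z|\le n/L^{K'+1}$ by Lemma~\ref{bad}. By (\ref{closure}), each $w\notin Z$ satisfies $|F(w)\cap Z|\le D/32+2h\le D/16$. So $Z$ is admissible, and $\Gamma-Z$ has a perfect $H$-tiling by Theorem~\ref{robust}. Add a copy of $H$ on each $Q_v$ that is an edge of $\cK^+$. The resulting tiling misses at most $\iota(\Gamma)+|S_2|+2|S_1|+h-1$ vertices, and Claim~\ref{errors} completes the proof. \qed

\end{document}
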